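\documentclass[11pt]{article}
\usepackage{amsmath}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\demo}{\noindent{\it Proof. }}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}

\title{Multiple Jets and Sharp Decay Exponents for Steady\\
2D Navier-Stokes Flows with Zero Net Force}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guillod found numerically that a steady plane Navier-Stokes flow with zero
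net force can form two or more wakes, and then decay like $|x|^{-1/3}$
rather than at the Stokes rate $|x|^{-1}$. We prove that this slow decay
occurs. For each $n\ge2$ we exhibit smooth, compactly supported forces with
zero net force and torque that drive a flow with decay exponent exactly $1/3$,
whose vorticity concentrates along $n$ rays. We also obtain a decay rate
for large data: every compactly supported force with dihedral symmetry, whose
curl has one sign in a fundamental sector, drives a flow whose exponent is
either $1/3$ or at least $1$.
\end{abstract}

\section{Introduction}\label{sec:1}

We consider smooth solutions to the steady Navier-Stokes system on $\RR^2$,
\beq
u\cdot\nabla u+\nabla p=\Delta u+f,\quad \dv u=0,\quad
\lim_{|x|\to\infty}u(x)=0,
\label{1.1}
\eeq
with $f\in C_0^\infty(\RR^2,\RR^2)$. Our aim is to determine the
{\it decay exponent}
\beq
a(u)=\sup\{a\ge0: u(x)=O(|x|^{-a})\}
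\label{1.2}
\eeq
in a setting where the net force $\int f\,dx$ vanishes.

Fix $n\ge2$, set $\beta=\pi/n$, and let $\Sigma$ be the sector
$\{0<\theta<\beta\}$. The reflections across the sides of $\Sigma$
generate a dihedral group. A vector field $v$ is called {\it symmetric} if
$v(Tx)=Tv(x)$ for all $T$ in this group. Symmetric forces have zero net force
and zero torque. We say that $f$ is {\it admissible} if it is symmetric
and, for some $M$ and some $L\ge0$, its curl $g=\rot f$ satisfies
\beq
0\le g\le M\ \text{ on }\Sigma,\qquad
g(x)=0\ \text{ for }x\in\Sigma,\ |x-(L,0)|\ge1.
\label{1.3}
\eeq
The support condition is a normalization, since scaling always achieves it
with $L=0$. We set
\beq
F=\int_\Sigma x_2\,g(x)\,dx.
\label{1.4}
\eeq
The model case consists of $n$ equal forces pointing away from the origin:
\beq
f(x)=\sum_{j=1}^n f_0(|x-L\xi_j|)\,\xi_j,\quad
\xi_j=(\cos2j\beta,\sin2j\beta),\quad L\sin\beta\ge1,
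\label{1.5}
\eeq
where $f_0\ge0$ is nonincreasing and supported in $[0,1)$. Here $M$ and
$F=\frac12\int f_0(|x|)\,dx$ do not depend on $L$.

Write $u=\nabla^\perp\psi=(\pa_2\psi,-\pa_1\psi)$, with $\psi(0)=0$, and
$\om=\rot u=-\Delta\psi$, so that
\beq
u\cdot\nabla\om-\Delta\om=g.
\label{1.6}
\eeq
Let $G$ be the Dirichlet Green function of $\Sigma$. Symmetry enters
our analysis through the following fact.

\begin{proposition}\label{p1.1}
If $f$ is admissible and $u$ is a symmetric solution to (\ref{1.1}), then
$\psi=\om=0$ on $\pa\Sigma$, $\om\to0$ at infinity, and on $\Sigma$
\beq
\om\ge0,\qquad \psi(x)=\int_\Sigma G(x,y)\om(y)\,dy.
\label{1.7}
\eeq
\end{proposition}

Indeed, $\psi$ and $\om$ are odd across the sides of $\Sigma$. Interior
estimates for the Stokes system show that $\om\to0$, so the maximum
principle for (\ref{1.6}) gives $\om\ge0$. Thus $\psi$ is superharmonic and
$o(|x|)$. By the Phragm\'en-Lindel\"of principle $\psi\ge0$ and its greatest
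harmonic minorant is zero, which gives (\ref{1.7}).

Solutions vanishing at infinity for large symmetric data were constructed by
Galdi \cite{Ga}, Russo \cite{Ru}, and Pileckas and Russo \cite{PR} in exterior
domains, and by Guillod, Korobkov and Ren \cite{GKR} in the plane. These
constructions give no rate of decay, and finding one is raised as an open
problem in \cite[Chapter 1]{Gu} and \cite[\S1.3]{GKR}. Decay of order
$|x|^{-1}$ or faster is known for small data with enough symmetry, by work of
Yamazaki \cite{Y} and Guillod \cite{Gu}, and near certain rotating flows, by
work of Hillairet and Wittwer \cite{HW}. Hamel's explicit exterior flows can
decay slowly, but they carry a nonzero flux.

For nonzero net force, Guillod and Wittwer \cite{GuW} derived a formal
expansion led by a wake, the plane jet of Bickley \cite{Bi}, in which
$u\sim|x|^{-1/3}$ and $\om\sim|x|^{-1}$. In that case conservation of momentum
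forbids fast decay. When the net force vanishes there is no such obstruction,
and the Stokes solution is $O(|x|^{-1})$. Nevertheless, the computations in
\cite{Gu} show double wakes, and for large data three or more wakes.
To our knowledge, no flow of this kind has been shown to exist.

We prove two results. The first holds for forces of any size.

\begin{theorem}\label{t1.2}
Let $f$ be admissible.

(i) No symmetric solution to (\ref{1.1}) has $1/3<a(u)<1$.

(ii) There is a symmetric solution with $\nabla u\in L^2(\RR^2)$ for which
either $a(u)=1/3$ or $a(u)\ge1$.
\end{theorem}

For $n=4$ and small forces, solutions with $a(u)\ge1$ exist; cf.~\cite{Gu}.
Our second result shows that fast decay is impossible once the $n$ forces
are far enough apart, however weak each of them is.

\begin{theorem}\label{t1.3}
Given $n\ge2$ and $M,F_0>0$, there is $L_0$ such that the following holds for
each admissible $f$ with $F\ge F_0$ and $L\ge L_0$.

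(i) Every symmetric solution to (\ref{1.1}) has $a(u)\le1/3$.

(ii) There is a symmetric solution, with $\nabla u\in L^2(\RR^2)$, such that
\beq
\limsup_{r\to\infty}\frac{\log\max_{|x|=r}|u|}{\log r}=-\frac13,\qquad
\limsup_{r\to\infty}\frac{\log\max_{|x|=r}|\om|}{\log r}=-1.
\label{1.8}
\eeq
Its vorticity concentrates along the rays $\RR^+\xi_j$: for each conical
neighborhood $\mathcal N$ of these rays,
\beq
\limsup_{r\to\infty}\frac{\log\int_{|x|<r}|\om|\,dx}{\log r}=\frac23,\qquad
\int_{\{|x|<r\}\setminus\mathcal N}|\om|\,dx=O(r^{1/2}).
\label{1.9}
\eeq
\end{theorem}

The exponents $-1/3$, $-1$ and $2/3$ are those of Bickley's jet. Our results
concern these exponents; we do not prove convergence to the jet profile.
We also leave open whether, for $n=2$, slow decay occurs for forces that are
small in a scale invariant sense.

The paper is organized as follows. In \S\ref{sec:2} we collect estimates and
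identities on $\Sigma$, and in \S\ref{sec:3} we construct a solution.
Sections \ref{sec:4}--\ref{sec:7} set up a cycle of estimates. The
circulation controls the vorticity (\S\ref{sec:4}). The vorticity is small
where $\psi$ is large (\S\ref{sec:5}), and this controls the velocity
(\S\ref{sec:6}). The momentum flux of a jet controls its circulation
(\S\ref{sec:7}). In \S\ref{sec:8} we show that this cycle improves any
exponent in $[0,1)$ other than $1/3$, which proves Theorem \ref{t1.2}.
In \S\ref{sec:9} we use the uniformity of the estimates in $L$ to prove
Theorem \ref{t1.3}.

\section{Estimates and identities on the sector}\label{sec:2}

From now on we place the origin at the point called $(L,0)$ in (\ref{1.3}).
Thus $\Sigma$ has vertex $(-L,0)$, and $g|_\Sigma$ vanishes outside $B_1$,
where $B_r=\{|x|<r\}$. Let $(r,\varphi)$ be polar coordinates about the new
origin, and set
\[
\mathcal C_\alpha=\{0<\varphi<\alpha\},\qquad \delta(x)=\dist(x,\pa\Sigma).
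\]
The convex set $\Sigma$ lies between $\mathcal C_\beta$ and the upper half
plane, and $\delta\asymp x_2$ on $\mathcal C_{\beta/2}$. Let $\Gamma_1$ be the
side of $\Sigma$ that is not horizontal, and let $\Gamma_-$ be the union of
$\Gamma_1$ and the segment from the vertex to the origin. On $\Gamma_-$ we have
$\beta\le\varphi\le\pi$. Integrals are over $\Sigma$ unless otherwise indicated.

The Green function satisfies
\beq
G(x,y)\le\frac{C\delta(y)}{|x-y|},\qquad
|\nabla_xG(x,y)|\le C\min\Bigl(\frac1{|x-y|},\frac{\delta(y)}{|x-y|^2}\Bigr),
\label{2.1}
\eeq
\beq
G(x,y)\ge c\ \text{ if }|x-y|\le\frac{\delta(x)}2,\qquad
G(x,y)\le\frac{C|x|\delta(y)}{|y|^2}\ \text{ if }|y|\ge2|x|.
\label{2.2}
\eeq
The first estimates in (\ref{2.1}) and (\ref{2.2}) follow by comparison with a
half plane and a disk. For the gradient bound, write $G$ as a signed sum over
the $2n$ images of $y$. None of them is closer to $x$ than $y$ is, and they
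fall into pairs of opposite sign at distance $2\delta(y)$. Integrating the
gradient bound from $0$ to $x$ gives the last estimate. The same estimates
hold for the Green function $H$ of the upper half plane, with $\delta(y)=y_2$.

Let $u$ be a symmetric solution to (\ref{1.1}), and set
$\Omega(r)=\max\{\om(x):x\in\overline\Sigma,\ |x|=r\}$.

\begin{proposition}\label{p2.1}
The function $\Omega$ is nonincreasing on $[1,\infty)$, and
\beq
\sup\om\le CM,\qquad \int|\nabla\om|^2\le CM^2,
\label{2.3}
\eeq
with $C$ independent of $u$ and $L$.
\end{proposition}
\demo
The first assertion is the maximum principle. For $k>0$, the function
$w=(\om-k)_+$ has compact support in $\Sigma$, and (\ref{1.6}) gives
$\int|\nabla w|^2=\int gw$. Extended by zero, $w$ vanishes on half of $B_1$, so
$\|w\|_{L^4(B_1)}\le C\|\nabla w\|_{L^2}$. Stampacchia's iteration in $k$
gives $\om\le CM$ on $\Sigma\cap B_1$, and hence on $\Sigma$. Letting
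$k\to0$ gives the second bound.
\qed

Orient $\pa\Sigma$ toward the vertex along the horizontal side and away from
it along $\Gamma_1$. Let $\pa_\tau$ be the corresponding tangential derivative.

\begin{proposition}\label{p2.2}
For $K\in C_0^\infty(\RR^2)$,
\beq
\int_{\pa\Sigma}K|\nabla\om|=\int\bigl(gK+\om\Delta K+\om\,u\cdot\nabla K\bigr),
\label{2.4}
\eeq
\beq
\Bigl|\int\om\,u\cdot\nabla K+\frac12\int_{\pa\Sigma}|u|^2\pa_\tau K\Bigr|
\le C\int|u|^2|\nabla^2K|.
\label{2.5}
\eeq
\end{proposition}
\demo
Let $\nu$ be the outward normal. Multiplying (\ref{1.6}) by $K$ and using
$\om=0$, $\pa_\nu\om\le0$ on $\pa\Sigma$, we get (\ref{2.4}). Next, the field
$Y=-\nabla^\perp K$ is divergence free, $u\cdot\nabla K=Y\cdot\nabla\psi$, and
$Y\cdot\nu=\pa_\tau K$. As $\nabla\psi$ is normal to $\pa\Sigma$,
\[
-\int\Delta\psi\;Y\cdot\nabla\psi=\sum_{i,j}\int\pa_iY_j\,\pa_i\psi\,\pa_j\psi
-\frac12\int_{\pa\Sigma}|\nabla\psi|^2\,Y\cdot\nu,
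\]
which gives (\ref{2.5}).
\qed

\section{Construction of a solution}\label{sec:3}

We use the following theorem of Korobkov, Pileckas and Russo \cite{KPR}: a
solution to the unforced steady Navier-Stokes system outside a disk in $\RR^2$,
with finite Dirichlet integral, converges uniformly at infinity to a constant
vector.

\begin{proposition}\label{p3.1}
For each admissible $f$ there is a symmetric solution to (\ref{1.1}) with
$\nabla u\in L^2(\RR^2)$ and
\beq
\int_{\Gamma_1}|u|^2\le\frac{2F}{\sin\beta}.
\label{3.1}
\eeq
\end{proposition}
\demo
For $\ep>0$ we first solve
\beq
\ep\om+u\cdot\nabla\om-\Delta\om=g\quad\text{on }\RR^2,
\label{3.2}
\eeq
with $u$ obtained from $\om$ by the Biot-Savart law. Let $X$ be the closed
convex set of continuous functions $\om$, odd under the reflections, such that
\[
0\le\om\le\frac M\ep\ \text{ on }\Sigma,\qquad \int\om\le\frac1\ep\int g,
\qquad |\om|\le Be^{-b\sqrt{1+|x|^2}}.
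\]
The corresponding velocities are bounded independently of $B$ and $b$. Hence
we can choose $b$ small, and then $B$ large, so that $Be^{-b\sqrt{1+|x|^2}}$
is a supersolution of (\ref{3.2}), with right side $|g|$, for all of them.
Solving the linear equation (\ref{3.2}) with $u$ given then maps $X$ to $X$, by
the maximum principle and integration over $\Sigma$. This map is continuous
and compact in the sup norm, so it has a fixed point. The fixed point is smooth,
and its velocity is $O(|x|^{-2})$.

Proposition \ref{p2.2} applies with $g-\ep\om$ in place of $g$. Take $K=x_2$,
cut off at a radius tending to infinity. Since $\pa_\tau x_2=\sin\beta$ on
$\Gamma_1$, we get (\ref{3.1}).

Multiplying (\ref{3.2}) by $\psi$ gives $\int\om^2\le\int g\psi$. Since
$G(x,y)=O(|y|^{-n})$, the norm $\|G(x,\cdot)\|_{L^2}$ is locally bounded in
$x$. So $\om$, and hence $\nabla u$, is bounded in $L^2$ uniformly in $\ep$.
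Also $u$ has mean zero on disks centered at the vertex. Elliptic regularity now
gives a subsequence converging in $C^\infty_{\rm loc}$ as $\ep\to0$. The
limit satisfies (\ref{1.6}), hence the differential equations in (\ref{1.1}),
and it satisfies (\ref{3.1}) by Fatou's lemma. By \cite{KPR} it has a limit at
infinity, which is zero by symmetry.
\qed

\section{Circulation and vorticity estimates}\label{sec:4}

In \S\S\ref{sec:4}--\ref{sec:8} we consider a symmetric solution satisfying
\beq
|u|\le A(1+|x|)^{-a}\ \text{ on }\Sigma,\qquad
|u|\le A^{1/2}\ \text{ on }\Sigma\cap B_8,
\label{4.1}
\eeq
with $0\le a<1$ and $A\ge2$. The Reynolds number at distance $r\ge1$ is then
at most
\[
\la=\la(r)=Ar^{1-a}.
\]
Constants may depend on $n$, $M$, $a$, and on the exponents and the constant
$C_0$ in a given statement. Unless we say otherwise, {\it they do not depend on
$A$, $L$ or $u$}.

On a convex subset of $\Sigma$, the integral of $\om\ge0$ is the circulation
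around the boundary. Hence, for $r\ge1$,
\beq
\int_{\Sigma\cap B_r}\om\le C\la.
\label{4.2}
\eeq
For $x\in\Sigma$ with $|x|=r\ge1$, and $\ell\le10r$, we similarly have
\beq
\int_{\Sigma\cap\{|y-x|<\ell\}}\om\le C\la\frac\ell r,\qquad
\psi(x)\le C\la\frac{\delta(x)}r.
\label{4.3}
\eeq
Multiplying $-\Delta\psi=\om$ by $\min((\psi-s)_+,h)$ and integrating over
$\Sigma\cap B_r$, we also get
\beq
\int_{B_r\cap\{s<\psi<s+h\}}|\nabla\psi|^2\le C\la h,\qquad s\ge0,\ h>0.
\label{4.4}
\eeq
Here and below, level sets are taken within $\Sigma$.

\begin{proposition}\label{p4.1}
Let $0\le\kappa\le1/2$, and assume
$\int_{\Sigma\cap B_r}\om\le C_0\la^{1-\kappa}$ for all $r\ge1$. Then
\beq
\Omega(r)\le C\la^{3/2-\kappa}r^{-2},\qquad r\ge1.
\label{4.5}
\eeq
In particular, (\ref{4.5}) always holds with $\kappa=0$.
\end{proposition}
\demo
We combine an energy estimate with the maximum principle, in the manner of
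Gilbarg and Weinberger \cite{GiW}. Each arc of $\Sigma\cap\{|x|=\rho\}$ ends on
$\pa\Sigma$. So for $2r\le\rho\le4r$ we have
$\Omega(4r)^2\le\Omega(\rho)^2\le2\int_{\Sigma\cap\{|x|=\rho\}}\om|\nabla\om|$.
Caccioppoli's inequality for (\ref{1.6}) gives
\[
\int_{2r<|x|<4r}|\nabla\om|^2\le\frac{C\la}{r^2}\int_{r<|x|<8r}\om^2 .
\]
Averaging over $\rho$, and setting $X(r)=\la^{3/2-\kappa}r^{-2}$, we obtain
\[
\Omega(4r)^2\le\frac{C\la^{1/2}}{r^2}\int_{r<|x|<8r}\om^2\le C_1X(r)\Omega(r).
\]
Since $X(r)\le16X(4r)$, the bound $\Omega\le C_2X$ passes from $r$ to $4r$
if $C_2\ge256C_1$. For $1\le r\le4$ it follows from (\ref{2.3}).
\qed

\section{Vorticity on high streamlines}\label{sec:5}

Formally, vorticity diffuses across a range $\la^{1/2}$ of values of $\psi$
while it travels a distance $r$. It could cross further along closed
streamlines, but there it should be nearly constant, by the principle of
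Prandtl and Batchelor \cite{Ba}. In this section we make this precise, with no
hypothesis on the geometry of the streamlines. We first show that an eddy with
nearly constant vorticity is shallow.

\begin{proposition}\label{p5.1}
Let $b>0$ and let $O$ be a bounded component of $\{\psi>b\}$. If
$\om_0/2\le\om\le2\om_0$ on $O$, for a constant $\om_0>0$, then
$\psi\le C_nb$ on $O$.
\end{proposition}
\demo
Let $v=\psi-b$ on $O$ and $v=0$ elsewhere. Let $m=v(x_*)$ be its maximum, and
set $\ell=(m/\om_0)^{1/2}$. Since $\Delta v\ge-2\om_0$, the mean of $v$ on the
disk $|x-x_*|<\ell$ is at least $3m/4$. So $O$ fills at least three quarters of
this disk. Discarding the points with $\delta<\ell/10$, we see that $O$ meets
the convex set
\[
P=\{x\in\Sigma:\delta(x)\ge\ell/10,\ |x-x_*|\le C\ell\}
\]
in a set of area at least $\ell^2$. We take $C=C(n)\ge1$ so large that $P$
contains a disk of radius $3\ell$.

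By (\ref{2.2}) and Harnack's inequality, $G\ge c_n$ on $P\times P$. Hence
(\ref{1.7}) gives $\psi\ge c_nm/2$ on $P$. If $c_nm/2>b$, then $P\subset O$.
But then $-\Delta v\ge\om_0/2$ on a disk of radius $3\ell$, and $v\ge9m/8$ at its
center, which is impossible. Thus $m\le2b/c_n$.
\qed

\begin{proposition}\label{p5.2}
Assume $\Omega(r)\le t(r):=C_0\la^{3/2-\kappa}r^{-2}$ for $r\ge1$, where
$C_0\ge1$ and $0\le\kappa\le1/2$. Then, for all $\rho\ge1$ and $x_0\in\Sigma$,
\beq
\psi(x_0)\ge C\la(\rho)^{1/2}\log\la(\rho)\ \Longrightarrow\
\om(x_0)\le4t(\rho).
\label{5.1}
\eeq
\end{proposition}
\demo
Suppose $\om(x_0)>4t(\rho)$. Fix a regular value $t\in(t(\rho),2t(\rho))$ of
$\om$. Set $s_0=A^{1/2}$, so that $\psi\le s_0$ on $\Sigma\cap B_1$. For
$s_0\le s<\psi(x_0)$, let $O_s$ be the component of $\{\psi>s,\ \om>t\}$ that
contains $x_0$. These sets decrease with $s$ and lie in $B_\rho\setminus B_1$.
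They are simply connected, by the minimum principle for $\psi$ and $\om$.
By Sard's theorem, for almost every $s$ the boundary $\pa O_s$ is a piecewise
smooth Jordan curve. We call such $s$ regular. Set
\[
E(s)=\int_{O_s}|\nabla\om|^2,\qquad
I(s)=\int_{\pa O_s\cap\{\psi=s\}}|\nabla\om|.
\]

Let $s$ be regular. By (\ref{1.6}) there is a function $\gamma_s$ on
$\overline O_s$ with
\beq
\nabla\gamma_s=(\psi-s)\nabla\om-\nabla^\perp\om.
\label{5.2}
\eeq
This is the auxiliary function of Amick \cite{A}, formed with the stream
function $\psi-s$. Solving (\ref{5.2}) for $\nabla\om$ and taking the curl gives
an equation $\Delta\gamma_s+Z\cdot\nabla\gamma_s=0$ with $Z$ smooth. So
$\gamma_s$ obeys both the maximum and the minimum principle.

On each arc of $\pa O_s$, either $\psi=s$ or $\om=t$. Hence the tangential
derivative of $\gamma_s$ is $\pa_\nu\om$, up to orientation. In particular
$\int_{\pa O_s}\pa_\nu\om=0$. Also $\pa_\nu\om\le0$ on the arcs where $\om=t$.
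Therefore
\beq
\osc_{O_s}\gamma_s\le\int_{\pa O_s}(\pa_\nu\om)_+\le I(s).
\label{5.3}
\eeq
For regular $s_1<s_2$, the function $\gamma_{s_1}-\gamma_{s_2}$ differs from
$(s_2-s_1)\om$ by a constant, so
\beq
(s_2-s_1)\osc_{O_{s_2}}\om\le I(s_1)+I(s_2).
\label{5.4}
\eeq
Next, multiply (\ref{1.6}) by $\om-\inf_{O_s}\om$ and integrate over $O_s$.
The transport term drops out, because $u\cdot\nu=0$ on the arcs where $\psi=s$,
$\om$ is constant on the others, and the total flux of $u$ is zero. This gives
\beq
E(s)\le I(s)\osc_{O_s}\om.
\label{5.5}
\eeq

Let $\tau=C\la(\rho)\ge1$ be the constant in (\ref{4.4}) for $r=\rho$, and
set $h=4\tau^{1/2}$. Suppose $s\ge s_0$ and $s+3h<\psi(x_0)$. By the coarea
formula and the Cauchy-Schwarz inequality, the integral of $I$ over any
subinterval of $(s,s+3h)$ of length $h$ is at most $(E(s)\tau h)^{1/2}$. So there
are regular $s_1\in(s,s+h)$ and $s_2\in(s+2h,s+3h)$ with
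$I(s_i)\le2(E(s)\tau/h)^{1/2}$. Now (\ref{5.4})--(\ref{5.5}) give
\beq
\osc_{O_{s+3h}}\om\le4E(s)^{1/2},\qquad
E(s+3h)\le\frac{8\tau}{h^2}E(s)=\frac12E(s).
\label{5.6}
\eeq

We have $E(s_0)\le C$ by (\ref{2.3}), and
$t(\rho)\ge\rho^{-2}\ge\la(\rho)^{-2/(1-a)}$. Iterating (\ref{5.6}) at most
$C\log\la(\rho)$ times, we reach a level $b\le C\la(\rho)^{1/2}\log\la(\rho)$
such that either $\psi(x_0)\le b$ or $\osc_{O_b}\om\le t(\rho)$. In the second
case $\om>t$ on $\overline O_b$, so $O_b$ is a bounded component of
$\{\psi>b\}$. Proposition \ref{p5.1} applies with $\om_0=\om(x_0)$. In both
cases $\psi(x_0)\le Cb$, which proves (\ref{5.1}).
\qed

We will use this in the following form.

\begin{proposition}\label{p5.3}
Assume (\ref{4.5}). Let $q\ge1$, set $\sigma=(q+3)/2-\kappa$, and suppose
$(1-a)\sigma\le2$. Then, for each $\ep>0$,
\beq
\psi(x)^q\om(x)\le C\la^{\sigma+\ep}r^{-2},\qquad x\in\Sigma,\ |x|=r\ge1.
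\label{5.7}
\eeq
\end{proposition}
\demo
Let $b(\rho)$ be the threshold in (\ref{5.1}). Take $\rho=r$ if
$\psi(x)\le b(r)$, and otherwise take $\rho>r$ with $b(\rho)=\psi(x)$. In both
cases
\[
\psi(x)^q\om(x)\le4b(\rho)^qt(\rho)\le
C\la(\rho)^\sigma\rho^{-2}(\log\la(\rho))^q.
\]
The function $\la(\rho)^\sigma\rho^{-2}$ is nonincreasing, and
$\la(\rho)\le C\la(r)^2$ by (\ref{4.3}).
\qed

\section{Velocity estimates}\label{sec:6}

Take a Whitney cover of $\Sigma$ by disks $Q$, with centers $z_Q$ and radii
$\ell_Q=\delta(z_Q)/8$, whose doubles $2Q$ have bounded overlap. A disk of radius
$\rho\ge\ell$ meets at most $C\rho/\ell$ of those with $\ell_Q\asymp\ell$. Set
$\mu_Q=\int_Q\om$. By (\ref{1.7}) and (\ref{2.2}), $\psi\ge c\mu_Q$ on $Q$.
Thus, for $r=|z_Q|\ge2$, the estimate (\ref{5.7}) implies
\beq
\mu_Q^q\sup_Q\om\le C\la^{\sigma+\ep}r^{-2},\qquad
\mu_Q\le C\la^{(\sigma+\ep)/(q+1)}\Bigl(\frac{\ell_Q}r\Bigr)^{2/(q+1)}.
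\label{6.1}
\eeq

\begin{proposition}\label{p6.1}
If (\ref{4.5}) holds with $0<\kappa\le1/2$, then
\beq
|u(x)|\le C\la(R)^{1-\kappa/4}R^{-1},\qquad x\in\Sigma,\ |x|=R\ge8.
\label{6.2}
\eeq
\end{proposition}
\demo
Set $V(r)=\la^{1-\kappa/3}/r$, a multiple of a power of $r$ with exponent in
$(-1,0)$. Use (\ref{6.1}) with $q=1$ and $\ep=\kappa/3$, together with
(\ref{4.5}). For $r=|z_Q|\ge2$ this gives
\[
\mu_Q\sup_Q\om\le CV(r)^2,\qquad
\frac{\mu_Q}{\ell_Q}\le C\min\bigl(V(r),\la^{3/2}\ell_Qr^{-2}\bigr).
\]
We estimate $\int|\nabla_xG(x,y)|\om(y)\,dy$ by means of (\ref{2.1}). The disks
with $|z_Q|<2$ contribute at most $CR^{-2}\le CV(R)$. Boundedly many disks
satisfy $x\in2Q$, and each contributes at most
$C(\mu_Q\sup_Q\om)^{1/2}\le CV(R)$.

Any other disk contributes at most $C\mu_Q\ell_Q|x-z_Q|^{-2}$. Group these
disks by the dyadic sizes $r\asymp|z_Q|$ and $\ell\asymp\ell_Q$. Over one
group, the sum of $\ell^2|x-z_Q|^{-2}$ is at most $C$ if $r\asymp R$, and at
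most $C\ell r/\max(r,R)^2$ otherwise. Summing in $\ell$ gives
$CV(R)\log\la(R)$ in the first case and $CV(r)r^2/\max(r,R)^2$ in the second.
Summing in $r$, we get $|u(x)|\le CV(R)\log\la(R)$, and (\ref{6.2}) follows.
\qed

\section{The momentum flux of a jet}\label{sec:7}

In this section we assume a bound on the first moment of the vorticity:
\beq
\int_{\Sigma\cap B_r}\delta\,\om\le rS(r)\ \text{ for }r\ge1,\qquad
S(r)=S_0r^s,\quad S_0\ge1,\quad 0\le s<1.
\label{7.1}
\eeq
Constants will not depend on $S_0$. Let $\om_1=\om$ on $\mathcal C_{\beta/2}$
and $\om_1=0$ elsewhere, and let $\psi_1(x)=\int H(x,y)\om_1(y)\,dy$. By
(\ref{2.1})--(\ref{2.2}),
\beq
\int_{\Sigma\cap B_r}(\psi+\psi_1)\le Cr^2S(r).
\label{7.2}
\eeq
The function $\psi_0=\psi-\psi_1$ is harmonic on $\mathcal C_{\beta/2}$ and
vanishes on the positive $x_1$-axis. By reflection and (\ref{7.2}),
\beq
|\pa_2\psi_0|\le\frac{CS}r,\qquad|\pa_1\psi_0|\le\frac{CSx_2}{r^2}\qquad
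\text{on }\mathcal C_{\beta/4}\setminus B_1.
\label{7.3}
\eeq

Fix $\chi$ increasing from $0$ to $1$, with $\chi'=\vartheta^2$, where
$\vartheta\in C_0^\infty(1/4,4)$ is positive on $[1/2,2]$. Fix a smooth
$\zeta(\varphi)$ equal to $1$ for $\varphi\le\beta/8$ and to $0$ for
$\varphi\ge\beta/4$. For $R\ge8$ set
\[
K_R(x)=x_2\,\chi(x_1/R)\,\zeta(\varphi).
\]
On $\Sigma$ this function vanishes for $x_1\le R/4$, and
\beq
|\pa_1K_R|\le\frac{Cx_2}r,\quad|\pa_2K_R|\le C,\quad
|\nabla^2K_R|\le\frac Cr,\quad|\Delta K_R|\le\frac{Cx_2}{r^2}.
\label{7.4}
\eeq
We symmetrize the nonlinear term, as in Delort \cite{D}, setting
\[
N_R(x,y)=\nabla_x^\perp H(x,y)\cdot\nabla K_R(x)
+\nabla_y^\perp H(x,y)\cdot\nabla K_R(y).
\]
Let $\mathcal P$ be the set of pairs $x,y\in\mathcal C_{\beta/8}$ with
$1/4\le|x|/|y|\le4$. Our substitute for the momentum flux of the jet at
distance $R$ is
\[
J(R)=\iint_{\mathcal P}N_R(x,y)\,\om(x)\om(y)\,dx\,dy.
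\]

To compute the kernel, write
\[
d=x_1-y_1,\quad D=|x-y|,\quad D_*^2=d^2+(x_2+y_2)^2,\quad
w=\frac1{D^2}-\frac1{D_*^2}=\frac{4x_2y_2}{D^2D_*^2}.
\]
Then $2\pi H=\log(D_*/D)$, so $2\pi\pa_{x_1}H=-dw$ and
$2\pi\pa_{x_2}H=(x_2+y_2)D_*^{-2}-(x_2-y_2)D^{-2}$. With $k=\chi(\cdot/R)$ and
$\Theta=k'(x_1)+k'(y_1)$, we find that on $\mathcal P$
\beq
2\pi N_R=w\Bigl[\frac{d^2\Theta}2+d\bigl(k(x_1)-k(y_1)\bigr)
-\frac{x_2^2-y_2^2}2\bigl(k'(x_1)-k'(y_1)\bigr)\Bigr].
\label{7.5}
\eeq
In particular, only pairs with $|x|\asymp|y|\asymp R$ contribute to $J(R)$. Call
this part $\mathcal P_R$. The first two terms in (\ref{7.5}) are nonnegative;
sign properties of this type were used for unsteady Euler flows in \cite{ISG}.
Set
\[
W_R=\mathcal C_{\beta/8}\cap\{R\le|x|\le2R\},\qquad
\mathcal Q(R)=\iint_{W_R\times W_R}d^2w\;\om(x)\om(y)\,dx\,dy.
\]

\begin{proposition}\label{p7.1}
For $8\le R\le R'$ we have
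\beq
c\,\mathcal Q(R)-CS(R)^2\le RJ(R)\le
C\iint_{\mathcal P_R}\frac{x_2y_2}{D_*^2}\,\om(x)\om(y)\,dx\,dy+CS(R)^2,
\label{7.6}
\eeq
\beq
|J(R)-J(R')|\le C\int_R^{2R'}\frac{S(r)^2}{r^2}\,dr.
\label{7.7}
\eeq
\end{proposition}
\demo
We have $|x_2^2-y_2^2|\le DD_*$. Since $\chi'=\vartheta^2$, we also have
$|k'(x_1)-k'(y_1)|\le C|d|R^{-3/2}\Theta^{1/2}$. So the last term in brackets
in (\ref{7.5}) is at most $d^2\Theta/4+CD^2D_*^2R^{-3}$ in absolute value.
Hence, on $\mathcal P_R$,
\[
c\,d^2w\,\Theta-\frac{Cx_2y_2}{R^3}\le N_R\le
\frac{Cd^2w}R+\frac{Cx_2y_2}{R^3}.
\]
Now $\Theta\ge c/R$ on $W_R\times W_R$, and $d^2w\le4x_2y_2D_*^{-2}$. Together
with (\ref{7.1}), this gives (\ref{7.6}).

For (\ref{7.7}), apply (\ref{2.4}) to $K=K_R-K_{R'}$, which vanishes on
$\pa\Sigma$ and on $B_1$:
\beq
0=\int\om\bigl(\Delta K+\nabla^\perp\psi_0\cdot\nabla K\bigr)
+\frac12\iint(N_R-N_{R'})\,\om_1(x)\om_1(y)\,dx\,dy.
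\label{7.8}
\eeq
Let $\mathbf 1$ be the indicator function of $\{R/4\le|x|\le8R'\}$. By
(\ref{7.3})--(\ref{7.4}), the first integrand is at most
$C\mathbf 1\,Sx_2r^{-2}\om$ in absolute value. We claim that, off $\mathcal P$,
\beq
|N_R-N_{R'}|\le\frac{Cx_2y_2}{(|x|+|y|)^2}
\Bigl(\frac{\mathbf 1(x)}{|x|}+\frac{\mathbf 1(y)}{|y|}\Bigr).
\label{7.9}
\eeq
Fix a small $c=c(n)$. If $D\ge c(|x|+|y|)$, then (\ref{7.9}) follows from
(\ref{7.4}) and the bounds $|\pa_{x_2}H|\le Cy_2D^{-2}$ and
$|\pa_{x_1}H|\le Cx_2y_2D^{-3}$. Otherwise, since $(x,y)\notin\mathcal P$, we
have $x_2\asymp y_2\asymp|x|\asymp|y|$. The image part of $H$ then contributes
$O(1/|x|)$. So does the singular part, because it is paired with
$\nabla K(x)-\nabla K(y)$. This proves (\ref{7.9}).

By (\ref{7.1}), $\int y_2(r+|y|)^{-2}\om_1(y)\,dy\le CS(r)/r$. So each dyadic
$r$ between $R/4$ and $8R'$ contributes at most $CS(r)^2/r$ to the first
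integral in (\ref{7.8}), and to the part of the second off $\mathcal P$. This
gives (\ref{7.7}).
\qed

A jet with Reynolds number $\la$ at distance $R$ has momentum flux of order
$\la^{3/2}/R$. We now show that a smaller flux forces a smaller circulation.

\begin{proposition}\label{p7.2}
Let $0<\eta\le1/2$, and assume that for all $R\ge8$
\beq
S(R)^2\le C_0\la(R)^{3/2-\eta},\qquad RJ(R)\le C_0\la(R)^{3/2-\eta}.
\label{7.10}
\eeq
Then $\int_{\Sigma\cap B_r}\om\le C\la(r)^{1-\eta/5}$ for all $r\ge1$.
\end{proposition}
\demo
By (\ref{2.3}), it suffices to prove this bound for the integral over
$\{R\le|x|\le2R\}$, with $R$ larger than a constant depending on $n$.

{\it Step 1: outside $\mathcal C_{\beta/8}$.} Multiply $-\Delta\psi=\om$ by a
cutoff supported in $\{R/2<|x|<4R,\ \varphi>\beta/16\}$. Integrating by parts
twice and using (\ref{7.2}), we get
\beq
\int_{R\le|x|\le2R,\ \varphi\ge\beta/8}\om\le
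\int_{\Gamma_-\cap\{R/2<|x|<4R\}}|u|+CS(R).
\label{7.11}
\eeq
To bound the boundary term, consider the linear function
$\xi=r\sin(\varphi-\beta/2)$. It satisfies $\pa_\tau\xi=\sin(\beta/2)$ on both
parts of $\Gamma_-$, and $\xi\asymp r$ for $3\beta/4\le\varphi\le\pi$. In
(\ref{2.4})--(\ref{2.5}) take
\[
K=\chi_1(\xi/R)\,\zeta_1(\varphi)\,\chi_2(r/R').
\]
Here $\chi_1$ is nondecreasing, vanishes near $0$, is constant near infinity,
and has $\chi_1'\ge1$ on $[\frac12\sin(\beta/2),4]$. The factor $\zeta_1$ is
$0$ for $\varphi\le3\beta/4$ and $1$ for $\varphi\ge\beta$, and $\chi_2\ge0$ is
a cutoff equal to $1$ on $[0,1]$. Then $gK=0$ and $|\nabla^2K|\le Cr^{-2}$. The
boundary term containing $\chi_2'$ tends to zero as $R'\to\infty$, since
$u\to0$. We obtain
\[
\frac1R\int_{\Gamma_-\cap\{R/2<|x|<4R\}}|u|^2\le
C\int_{|x|\ge cR}\frac{|u|^2+\om}{|x|^2}.
\]
On a dyadic annulus of radius $r$, Caccioppoli's inequality, (\ref{4.3}),
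(\ref{7.1}) and (\ref{7.2}) give
\[
\int_{|x|\asymp r}|u|^2\le C\int_{|x|\asymp r}
\Bigl(\om\psi+\frac{\psi^2}{r^2}\Bigr)\le C\la(r)S(r),
\]
and $\int_{|x|\asymp r}\om\le C\la(r)$. Summing over $r$ and using the
Cauchy-Schwarz inequality, we see that (\ref{7.11}) is at most
$C(\la S)^{1/2}+CS\le C\la^{7/8}$. This suffices, as $\eta/5<1/8$.

{\it Step 2: inside $\mathcal C_{\beta/8}$.} Write $\int_{W_R}\om=m\la$, with
$\la=\la(R)$. By (\ref{4.2}), $m\le C$, and we may assume $m\ge1/\la$. By
(\ref{4.5}) with $\kappa=0$, the part of $W_R$ where $x_2\le cmR\la^{-1/2}$
carries at most half of this mass. The rest is covered by $C\log\la$ dyadic
layers. So there is a layer $W=W_R\cap\{h<x_2\le2h\}$ with
\beq
\int_W\om=m_1\la,\qquad m_1\ge\frac{cm}{\log\la},\qquad h\ge cm_1R\la^{-1/2}.
\label{7.12}
\eeq
Set $\ell=C_1h/m_1$, with $C_1$ large. If $\ell>R$, then (\ref{7.1}) gives
$m_1^2\la\le CS$.

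If $\ell\le R$, give $W\times W$ the measure $\om(x)\om(y)\,dx\,dy$. Cut $W$
into at most $3R/\ell$ vertical slabs of width $\ell$. By the Cauchy-Schwarz
inequality, the pairs with $|d|\le\ell$ have measure at least
\[
(m_1\la)^2\frac\ell{3R}=\frac{C_1}3\,m_1\la^2\frac hR.
\]
By (\ref{4.3}), the pairs with $|d|\le h$ have measure at most $Cm_1\la^2h/R$.
So, for $C_1$ large, the pairs with $h\le|d|\le\ell$ have measure at least
$m_1\la^2h/R$. For these pairs $d^2w\ge ch^2/\ell^2\ge cm_1^2$. Hence
$\mathcal Q(R)\ge cm_1^4\la^{3/2}$, by (\ref{7.12}).

In both cases, (\ref{7.6}) and (\ref{7.10}) yield
\[
m_1^4\la^{3/2}\le C\bigl(\mathcal Q(R)+S(R)^2\bigr)\le C\la^{3/2-\eta}.
\]
Thus $m\le C\la^{-\eta/4}\log\la\le C\la^{-\eta/5}$.
\qed

\section{Improvement of the decay exponent}\label{sec:8}

We now close the cycle of estimates.

\begin{proposition}\label{p8.1}
There is a continuous function $\kappa(a)>0$ on $[0,1/3)\cup(1/3,1)$ such that
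(\ref{4.1}) implies
\beq
|u(x)|\le CA^{1-\kappa(a)}|x|^{-a-(1-a)\kappa(a)},\qquad x\in\Sigma,\ |x|\ge8,
\label{8.1}
\eeq
in each of the following cases.

(i) $1/3<a<1$. Here $C$ depends only on $n$, $M$ and $a$.

(ii) $0\le a<1/3$ and $u\in L^2(\Gamma_1)$. Here $C$ may also depend on $u$
and $L$.
\end{proposition}
\demo
We verify (\ref{7.1}) and (\ref{7.10}) with $\eta$ continuous in $a$. Then
Propositions \ref{p7.2}, \ref{p4.1} and \ref{p6.1}, applied in this order, give
(\ref{8.1}) with $\kappa(a)=\eta/20$.

(i) Set $\eta=3/4-1/(1+a)>0$. Use (\ref{6.1}) with $\kappa=0$ and
$q=(1+3a)/(1-a)$. Then $\sigma=2/(1-a)$ and $\sigma/(q+1)=1/(1+a)$. Summing
$\ell_Q\mu_Q$ over the disks that meet $B_r$, we get (\ref{7.1}) with
\[
S=C\la^{3/4-\eta/2}.
\]
This is the first half of (\ref{7.10}). Since the exponent $s$ of $S$ is less
than $1/2$, (\ref{7.7}) gives
\beq
J(R)\le\frac{CS(R)^2}R+\limsup_{R'\to\infty}J(R').
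\label{8.2}
\eeq
It remains to show that the upper limit is not positive.

Use (\ref{6.1}) again, now with $1<q<3$. For disks with $|z_Q|\asymp R'$ it
gives $\mu_Q\le\mu(\ell_Q)$, where
\[
\mu(\ell)=C\la(R')^{(q+3)/(2q+2)+\ep}\Bigl(\frac\ell{R'}\Bigr)^{2/(q+1)},
\qquad \frac12<\frac2{q+1}<1.
\]
On $\mathcal P_{R'}$ we have $x_2\asymp\ell_Q$ for $x\in Q$. For fixed $x$ with
$x_2\asymp\ell$, and $\ell'\ge\ell$, the integral of $x_2y_2D_*^{-2}\om(y)$ over
the points $y$ with $y_2\asymp\ell'$ is therefore at most
$C\mu(\ell')\ell/\ell'$. By symmetry in $x$ and $y$, the double integral in
(\ref{7.6}), at radius $R'$, is bounded by the dyadic sum
\[
C\sum_{\ell\le CR'}\frac{R'}\ell\mu(\ell)\sum_{\ell'\ge\ell}
\mu(\ell')\frac\ell{\ell'}\le C\sum_{\ell\le CR'}\frac{R'}\ell\mu(\ell)^2
\le C\la(R')^{(q+3)/(q+1)+2\ep}.
\]
As $3(1-a)/2<1$, this is $o(R')$ when $q$ is close to $3$ and $\ep$ is small.
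Also $S(R')^2=o(R')$. So (\ref{8.2}) gives the second half of (\ref{7.10}).

(ii) Let $r$ be large compared with $L$. For $y\in\Sigma$ with
$r\le|y|\le2r$, and $x\in\Gamma_1$ with $4r\le|x|\le8r$, we have
$-\pa_{\nu_x}G(x,y)\ge c\delta(y)r^{-2}$. This follows by mapping $\Sigma$
conformally onto a half plane. Hence
\[
\int_{r\le|y|\le2r}\delta\,\om\le
Cr^2\min_{\Gamma_1\cap\{4r\le|x|\le8r\}}|u|\le Cr^{3/2}.
\]
Thus (\ref{7.1}) holds with
\beq
S(r)=Cr^{1/2},
\label{8.3}
\eeq
and (\ref{7.7}) gives $J(R)\le J(8)+C\log R$. Take $\eta=3/4-1/(2-2a)>0$. Then
$(1-a)(3/2-\eta)>1$, so (\ref{7.10}) holds.
\qed

\noindent{\it Proof of Theorem \ref{t1.2}.}
If $u=O(|x|^{-a})$, then (\ref{4.1}) holds for large $A$. Suppose
$1/3<a(u)<1$. Applying Proposition \ref{p8.1}(i) with $a$ slightly less than
$a(u)$, we obtain an exponent larger than $a(u)$, a contradiction. For the
solution of Proposition \ref{p3.1}, Proposition \ref{p8.1}(ii) excludes
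$0\le a(u)<1/3$ in the same way. If $a(u)=0$ we use $a=0$.
\qed

\section{Formation of jets}\label{sec:9}

It remains to exclude fast decay when $L$ is large. The momentum $F$ supplied
in $\Sigma$ must be carried at least as far as $\Gamma_1$. We show that a
rapidly decaying flow is too weak at that distance to carry it.

\begin{proposition}\label{p9.1}
Suppose $L\sin\beta\ge32$, and let $u$ be a symmetric solution with
$a(u)>1/3$. Then
\beq
F\le CL^{-1/2}(\log L)^4,
\label{9.1}
\eeq
with $C$ depending only on $n$ and $M$.
\end{proposition}
\demo
By Theorem \ref{t1.2}(i), $u=O(|x|^{-3/4})$. We take $a=3/4$. Let $\chi_R$ be a
standard cutoff, equal to $1$ on $B_R$ and supported in $B_{2R}$.

We first bound $u$ near the origin. Use $K=\psi\chi_R$ in (\ref{2.4}). By
(\ref{4.2})--(\ref{4.3}), the terms containing derivatives of $\chi_R$ are
$O(\la(R)^3R^{-2})$, which tends to zero. Hence
\beq
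\int\om^2=\int g\psi.
\label{9.2}
\eeq
Let $|x|\le16$. We have $G\le H$, and $G(x,y)\le C/|y|$ for $|y|\ge32$. For
$|y|\ge4L$, the maximum principle improves this to $CL^{1/2}|y|^{-3/2}$. Indeed,
since $\beta\le\pi/2$, there is a harmonic function, homogeneous of degree
$-3/2$ about the vertex, that is positive on the closed sector. It follows that
$\|G(x,\cdot)\|_{L^2}^2\le C\log L$. Now (\ref{9.2}) gives
$\|\om\|_{L^2}^2\le C\log L$, and so $\psi\le C\log L$ on $\Sigma\cap B_{16}$.
By (\ref{2.3}) and odd reflection,
\beq
|u|\le C_2\log L\quad\text{on }\Sigma\cap B_8,
\label{9.3}
\eeq
where we may take $C_2\ge1$.

Let $A_0=\sup_\Sigma(1+|x|)^{3/4}|u|$, which is finite. Then (\ref{4.1}) holds
with $A=\max(A_0,(C_2\log L)^2)$. Proposition \ref{p8.1}(i) and (\ref{9.3}) give
\[
A_0\le CA^{1-\kappa(3/4)}+CA^{1/2},
\]
and therefore $A\le C(\log L)^2$.

Finally, take $R=(L\sin\beta)/4$ and $K=x_2\chi_R$. The support of $K$ misses
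$\Gamma_1$, so $K$ vanishes on $\pa\Sigma$. Also $\nabla^2K$ is $O(1/R)$ and is
supported where $|x|\asymp R$. By (\ref{2.4})--(\ref{2.5}) and (\ref{4.2}),
\[
F\le\frac CR\int_{R\le|x|\le2R}(\om+|u|^2)\le\frac{C\la(R)^2}R=CA^2R^{-1/2},
\]
which gives (\ref{9.1}).
\qed

\noindent{\it Proof of Theorem \ref{t1.3}.}
Part (i) follows from Proposition \ref{p9.1}, since the right side of
(\ref{9.1}) tends to zero as $L\to\infty$. For (ii), take the solution of
Proposition \ref{p3.1}. By (i) and the proof of Theorem \ref{t1.2}, it has
$a(u)=1/3$. This is the first identity in (\ref{1.8}).

For each $a<1/3$, (\ref{4.2}) and (\ref{4.5}) give
\[
\int_{\Sigma\cap B_r}\om=O(r^{1-a}),\qquad\Omega(r)=O(r^{3(1-a)/2-2}).
\]
So the upper limits for $\om$ in (\ref{1.8}) and (\ref{1.9}) are at most $-1$ and
$2/3$. Suppose one of them were smaller. Then (\ref{4.5}) would hold for all
$a<1/3$ with a fixed $\kappa>0$, either directly or by Proposition \ref{p4.1}.
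Proposition \ref{p6.1} would give $a(u)\ge a+(1-a)\kappa/4$, and this exceeds
$1/3$ for $a$ close to $1/3$. Hence equality holds in both cases.

The argument for (\ref{7.11}) applies with any $\alpha>0$ in place of
$\beta/8$. Combined with (\ref{3.1}) and (\ref{8.3}), it gives
\[
\int_{R\le|x|\le2R,\ \varphi\ge\alpha}\om\le C_\alpha R^{1/2}
\]
for large $R$. Summing over dyadic $R$ and using symmetry, we obtain the last
assertion in (\ref{1.9}).
\qed

\noindent{\it Remark.}
Restrict the flow in Theorem \ref{t1.3}(ii) to the exterior of a disk that
contains the support of $f$. The result is an unforced exterior flow with
smooth boundary values, finite Dirichlet integral, and zero flux, net force and
torque, whose decay exponent is $1/3$. So the vanishing of these three
invariants does not imply $u=O(|x|^{-a})$ for any $a>1/3$.

\begin{thebibliography}{GuW}

\bibitem[A]{A} C.~J.~Amick, On Leray's problem of steady Navier-Stokes flow past
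a body in the plane, Acta Math.~161 (1988), 71--130.

\bibitem[Ba]{Ba} G.~K.~Batchelor, On steady laminar flow with closed streamlines
at large Reynolds number, J.~Fluid Mech.~1 (1956), 177--190.

\bibitem[Bi]{Bi} W.~G.~Bickley, The plane jet, Phil.~Mag.~23 (1937), 727--731.

\bibitem[D]{D} J.-M.~Delort, Existence de nappes de tourbillon en dimension deux,
J.~Amer.~Math.~Soc.~4 (1991), 553--586.

\bibitem[Ga]{Ga} G.~P.~Galdi, Stationary Navier-Stokes problem in a
two-dimensional exterior domain, in {\it Handbook of Differential Equations:
Stationary Partial Differential Equations}, Vol.~I, North-Holland, 2004.

\bibitem[GiW]{GiW} D.~Gilbarg and H.~F.~Weinberger, Asymptotic properties of
steady plane solutions of the Navier-Stokes equations with bounded Dirichlet
integral, Ann.~Scuola Norm.~Sup.~Pisa (4) 5 (1978), 381--404.

\bibitem[Gu]{Gu} J.~Guillod, Steady solutions of the Navier-Stokes equations in
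the plane, arXiv:1511.03938.

\bibitem[GKR]{GKR} J.~Guillod, M.~Korobkov and X.~Ren, Existence and uniqueness
for plane stationary Navier-Stokes flows with compactly supported force,
arXiv:2111.11042.

\bibitem[GuW]{GuW} J.~Guillod and P.~Wittwer, Asymptotic behaviour of solutions
to the stationary Navier-Stokes equations in two dimensional exterior domains
with zero velocity at infinity, arXiv:1307.6807.

\bibitem[HW]{HW} M.~Hillairet and P.~Wittwer, On the existence of solutions to
the planar exterior Navier Stokes system, arXiv:1207.3779.

\bibitem[ISG]{ISG} D.~Iftimie, T.~Sideris and P.~Gamblin, On the evolution of
compactly supported planar vorticity, Comm.~PDE 24 (1999), 1709--1730.

\bibitem[KPR]{KPR} M.~Korobkov, K.~Pileckas and R.~Russo, On convergence of
arbitrary $D$-solution of steady Navier-Stokes system in 2D exterior domains,
Arch.~Ration.~Mech.~Anal.~233 (2019), 385--407.

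\bibitem[PR]{PR} K.~Pileckas and R.~Russo, On the existence of vanishing at
infinity symmetric solutions to the plane stationary exterior Navier-Stokes
problem, Math.~Ann.~352 (2012), 643--658.

\bibitem[Ru]{Ru} A.~Russo, On the existence of $D$-solutions of the steady-state
Navier-Stokes equations in plane exterior domains, arXiv:1101.1243.

\bibitem[Y]{Y} M.~Yamazaki, The stationary Navier-Stokes equation on the whole
plane with external force with antisymmetry, Ann.~Univ.~Ferrara 55 (2009),
407--423.

\end{thebibliography}

\end{document}
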